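\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\nbdc}{nbdc}
\DeclareMathOperator{\Card}{Card}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rank}

\title{Digit changes of algebraic numbers: beyond the exponent $1/d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\xi$ be a real algebraic number of degree $d\ge2$. We prove that, in every integer base, the number of digit changes among the first $n$ digits of $\xi$ is at least a fixed power of $n$ for all large $n$. For infinitely many $n$ the exponent can be taken of order $(\log d)/d$. This passes, by an unbounded factor, the exponent $1/d$ of Bailey, Borwein, Crandall and Pomerance for the number of non-zero digits. Both results follow from a new inequality for the simultaneous approximation of algebraic numbers by sums of few signed powers of the base.
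\end{abstract}

\section{Introduction}

Fix an integer $b\ge2$. Let $\xi$ be an irrational number in $(0,1)$, and write
$$
\xi=\sum_{j\ge1}a_jb^{-j},\qquad a_j\in\{0,1,\dots,b-1\}.
$$
Following Bugeaud \cite{Bu07}, we count the digit changes of this expansion by
$$
\nbdc(n,\xi,b)=\Card\{1\le k\le n: a_k\ne a_{k+1}\}.
$$
This function grows linearly when $\xi$ is normal in base $b$, as every irrational algebraic number is expected to be \cite{Bor}.

Let $\xi$ now be algebraic of degree $d$. Two methods have given lower bounds. The first one counts the exceptional approximations in Ridout's theorem. Its best outcome is the estimate
\begin{equation}\label{BE}
\nbdc(n,\xi,b)\gg_d(\log n)^{3/2}(\log\log n)^{-1/2}
\end{equation}
of Bugeaud and Evertse \cite{BE}, valid for large $n$. The second one compares the expansions of $\xi,\xi^2,\dots,\xi^d$. With it, Bailey, Borwein, Crandall and Pomerance \cite{BBCP} showed that
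\begin{equation}\label{BBCP}
\Card\{1\le k\le n:a_k\ne0\}\gg_{\xi,b}n^{1/d}
\end{equation}
for large $n$ and $b=2$; see \cite[Chapter 8]{Bu12} for other bases. The proof of \eqref{BBCP} uses the positivity of the digits and does not bound the number of changes. Kaneko \cite{Ka10,Ka12} obtained the exponent $1/d$ for digit changes under arithmetic conditions on the minimal polynomial of $\xi$. This exponent is the natural limit of the second method: beyond it, the sums of $d$ positions of non-zero digits may leave no gap.

We prove that, with no condition on $\xi$ or $b$,
\begin{equation}\label{alln}
\nbdc(n,\xi,b)\ge n^{1/(2d+7)}\quad\text{for all large $n$,}
\end{equation}
and, as our main result, that
\begin{equation}\label{main}
\nbdc(n,\xi,b)\ge n^{(\log d)/(8d)}\quad\text{for infinitely many $n$.}
\end{equation}
As $d$ grows, the constant $8$ can be replaced by $2+o(1)$.

Neither Roth's Lemma nor the Subspace Theorem is used. If $\xi$ has few digit changes, truncations of its first powers form a rational point $r$ in a space of large dimension, close to an algebraic point. We filter the polynomials on this space by the excess of their order of vanishing, on a Galois-stable set of algebraic points, over their degree. Translation by $r$ respects this filtration up to a small loss, outside a subspace of small relative codimension. An interpolation theorem shows that this cannot happen. All the powers of $\xi$ share one set of algebraic points, while their contributions add up to a harmonic sum. This is the source of the factor $\log d$.

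The results on digits are stated in Section 2, and the Diophantine inequality behind them in Section 3. Section 4 contains two general lemmas. Sections 5 to 7 establish the essential case of the inequality, and the theorems are deduced in Section 8. Section 9 describes what remains open.

\section{Digit changes and gap series}

Let $n_1<n_2<\cdots$ be the indices $k$ with $a_k\ne a_{k+1}$, and let $[\,\cdot\,]$ denote the integer part. A single bound of the shape $m^{O(d)}$ controls a whole product of these indices.

\begin{theorem}\label{T1}
Let $\xi\in(0,1)$ be algebraic of degree $d\ge2$. Let $1\le t\le d-1$ and $\eps>0$. Then, for all sufficiently large $m$,
$$
n_m\,n_{[m^{1/2}]}\,n_{[m^{1/3}]}\cdots n_{[m^{1/t}]}\le m^{2d+6t+\eps}.
$$
\end{theorem}

\begin{theorem}\label{T2}
Let $\xi\in(0,1)$ be algebraic of degree $d\ge2$. Then \eqref{alln} holds, and
\begin{equation}\label{limsup}
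\limsup_{n\to\infty}\frac{\log\nbdc(n,\xi,b)}{\log n}\ \ge\
\frac{1+\frac12+\cdots+\frac1t}{2d+6t}\qquad(1\le t\le d-1).
\end{equation}
\end{theorem}

The choice $t=d-1$ gives \eqref{main}. For $t=[d/\log d]$, the right-hand side of \eqref{limsup} is $(\frac12+o(1))(\log d)/d$. For $t=10$, it exceeds $1/d$ as soon as $d\ge65$. At least $\frac12\nbdc(n,\xi,b)$ of the digits $a_1,\dots,a_{n+1}$ are non-zero, so in these degrees we also improve \eqref{BBCP}, for infinitely many $n$.

A classical test case is the series $\sum_{j\ge1}b^{-j^k}$. For $k=2$, its transcendence follows from Nesterenko's theorem, see \cite{DNNS}. In general, \eqref{BBCP} excludes the degrees below $k$, and Ghidelli \cite{Gh} excluded the degree $k$ for $k=3,4$.

\begin{corollary}\label{C1}
Let $k>1$ be real. The number $\sum_{j\ge1}b^{-[j^k]}$ is either transcendental or algebraic of degree at least $\frac12k(\log k-3)$.
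\end{corollary}

\section{Approximation by sums of few powers}

By an \emph{$m$-term number} we mean a sum of at most $m$ terms $\pm b^{-p}$ with $p\in\Z$, repetitions being allowed. We call the integers $p$ its exponents. From now on, $K$ is a number field of degree $d$ contained in the reals.

\begin{theorem}\label{T3}
Let $\theta_1,\dots,\theta_t\in K$ be such that $1,\theta_1,\dots,\theta_t$ are linearly independent over $\Q$, and let $\eps>0$. The following holds for all sufficiently large $m$. If $x_1,\dots,x_t$ are $m$-term numbers and $N_1,\dots,N_t\ge1$ are reals with
$$
|\theta_l-x_l|\le b^{-N_l}\qquad(1\le l\le t),
$$
then $N_1\cdots N_t\le m^{2d+6t+\eps}$.
\end{theorem}

The point is that the exponent involves $d+t$ and not $dt$. We shall reduce Theorem \ref{T3} to the next statement. For $\theta=(\theta_1,\dots,\theta_t)\in K^t$, let $\Lambda(\theta)$ be the subgroup of $\C^t$ generated by the $d$ conjugates of the vector $\theta$. It is free of rank at most $d$.

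\begin{proposition}\label{P}
Let $\theta_1,\dots,\theta_t\in K$ be irrational algebraic integers, where $t\ge1$, and put $\Lambda=\Lambda(\theta)$. Let $c\ge1$ and $0<\eps\le\frac12$. If the integer $m$ is sufficiently large, there are no reals $\Pi_1,\dots,\Pi_t\ge1$ with both of the following properties.
\begin{itemize}
\item[\rm(a)] For each $l$, some $cm$-term number $x_l$ satisfies $|\theta_l-x_l|\le b^{-m^6\Pi_l}$.
\item[\rm(b)] For each linear subspace $Y_0$ of $\C^t$ there is a set $I\subset\{1,\dots,t\}$ such that the coordinates with index in $I$ form a basis of the dual of $Y_0$, and
$$
\prod_{l\in I}\Pi_l\ge m^{(2+\eps)\rk(\Lambda\cap Y_0)}.
$$
\end{itemize}
\end{proposition}

\section{Degrees, orders of vanishing and curves}

Let $Y$ be a complex vector space of dimension $s\ge1$. We are given two bases $(Z_\nu)$ and $(Z'_\nu)$ of its dual, possibly equal, and positive weights $u=(u_\nu)$ and $v=(v_\nu)$. For a polynomial $Q$ on $Y$, let $\deg Q$ be the largest value of $u\cdot\alpha$ over the monomials $Z^\alpha$ occurring in $Q$. For $z\in Y$, let $\ord_zQ$ be the least value of $v\cdot\alpha$ over the monomials $(Z'-Z'(z))^\alpha$ occurring in the expansion of $Q$ at $z$. We set $\deg0=-\infty$ and $\ord_z0=+\infty$. For a finite non-empty set $\Sigma\subset Y$, put $\ord_\Sigma Q=\min_{z\in\Sigma}\ord_zQ$. Finally, $\tau_xQ$ is the polynomial $y\mapsto Q(x+y)$. It has the same degree as $Q$.

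Two filtrations of a vector space can be split by one basis. Here, for each pair $(a,o)$, take a basis of a complement of
$$
\{\deg<a,\ \ord_\Sigma\ge o\}+\{\deg\le a,\ \ord_\Sigma>o\}
\quad\text{in}\quad\{\deg\le a,\ \ord_\Sigma\ge o\}.
$$
Together these form a basis $(Q_i)$ of the polynomial ring, which we call \emph{adapted to $\Sigma$}. Put $d_i=\deg Q_i$ and $o_i=\ord_\Sigma Q_i$, and let $\varphi_i$ be the coordinate functionals. Then
\begin{equation}\label{adapted}
\varphi_i(Q)\ne0\quad\Longrightarrow\quad d_i\le\deg Q\ \text{ and }\ o_i\ge\ord_\Sigma Q.
\end{equation}

\begin{lemma}\label{pair}
Let $V$ be a space of polynomials stable under translations and derivations. Let $\Phi$ be a linear functional on $V$ that vanishes on the elements with $\deg<a$ and on those with $\ord_\Sigma>o$. For $Q\in V$, the polynomial $P(x)=\Phi(\tau_xQ)$ satisfies
$$
\deg P\le\deg Q-a,\qquad \ord_zP\ge\ord_{z+\Sigma}Q-o\quad(z\in Y).
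$$
\end{lemma}

\begin{proof}
In either coordinate system, the Taylor coefficient of index $\beta$ of $P$ at $z$ is $\Phi(\tau_z\partial_\beta Q)$, where $\partial_\beta=\partial^\beta/\beta!$. In the coordinates $Z$, we have $\deg\tau_z\partial_\beta Q\le\deg Q-u\cdot\beta$. In the coordinates $Z'$, we have $\ord_\Sigma\tau_z\partial_\beta Q\ge\ord_{z+\Sigma}Q-v\cdot\beta$. Both claims follow.
\end{proof}

Let $C\subset Y$ be a closed irreducible curve. Write $\mathrm{val}_p$ for the valuation at a point $p$ of its smooth projective model. We define
$$
e(C)=\sum_p\max\Big(0,\max_\nu\frac{-\mathrm{val}_p(Z_\nu)}{u_\nu}\Big),\qquad
\mu(C,\Sigma)=\sum_{z\in\Sigma}\ \sum_{p\mapsto z}\min_\nu\frac{\mathrm{val}_p(Z'_\nu-Z'_\nu(z))}{v_\nu}.
$$
Note that $e(C)>0$. If a polynomial $P$ does not vanish identically on $C$, it has as many zeros as poles on the model, whence
\begin{equation}\label{zp}
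\mu(C,\Sigma)\ord_\Sigma P\le e(C)\deg P.
\end{equation}

The next lemma is our zero estimate. As in the zero estimates on algebraic groups \cite{Ph}, it involves the sumset $s\Omega=\Omega+\cdots+\Omega$ with $s$ summands.

\begin{lemma}\label{curve}
Suppose that $C$ lies in no affine hyperplane of $Y$. Let $\Omega\subset C$ be finite and non-empty, and put $\lambda=\mu(C,\Omega)/e(C)$. Then
$$
\lambda^s\prod_\nu\frac{v_\nu}{u_\nu}\le\Card(s\Omega).
$$
\end{lemma}

\begin{proof}
Let $\mathcal P(\Sigma)$ be the span of the polynomials $Q$ with $\lambda\ord_\Sigma Q>\deg Q$. We claim that
\begin{equation}\label{move}
\tau_x\mathcal P(\Sigma+\Omega)\subset\mathcal P(\Sigma)\qquad(x\in C).
\end{equation}
Let $\lambda\ord_{\Sigma+\Omega}Q>\deg Q$. Take a basis adapted to $\Sigma$ and an index $i$ with $\lambda o_i\le d_i$. By \eqref{adapted} and Lemma \ref{pair}, the polynomial $P(x)=\varphi_i(\tau_xQ)$ satisfies
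$$
\lambda\ord_\Omega P\ge\lambda\ord_{\Sigma+\Omega}Q-\lambda o_i>\deg Q-d_i\ge\deg P.
$$
By \eqref{zp}, it vanishes on $C$. So, for $x\in C$, only basis elements with $\lambda o_i>d_i$ occur in $\tau_xQ$. This proves \eqref{move}.

Every element of $\mathcal P(\{0\})$ vanishes at $0$. Applying \eqref{move} $s$ times, we see that every element of $\mathcal P(s\Omega)$ vanishes at all the sums $x_1+\cdots+x_s$ with $x_i\in C$. The tangent directions at the smooth points of $C$ span $Y$, since a linear form killing all of them would be constant on $C$. Hence the addition map $C^s\to Y$ is dominant, and $\mathcal P(s\Omega)=0$.

Thus, for every $L>0$, no non-zero $Q$ has $\deg Q\le L$ and $\ord_{s\Omega}Q>L/\lambda$. Counting unknowns and linear conditions as $L\to\infty$, we get
$$
\frac{L^s}{s!\prod u_\nu}\le(1+o(1))\Card(s\Omega)\frac{(L/\lambda)^s}{s!\prod v_\nu}.\qedhere
$$
\end{proof}

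\section{Interpolation for the proof of Proposition \ref{P}}

In Sections 5 to 7 we assume that (a) and (b) hold. The implied constants depend only on $K,\theta,b,c,\eps$, and $m$ is large in terms of these data. Replacing $\Pi_l$ by $\min(\Pi_l,m^{3d})$ preserves (a) and (b), so we suppose that $\Pi_l\le m^{3d}$. Put
$$
\rho=1+\frac1m,\qquad w_0=\lceil m^{11/2}\rceil,\qquad w_j=\rho^jw_0.
$$
Let $J_l$ be the set of $j\ge0$ such that $w_{j+1}\le m^6\Pi_l$ and $(w_j,w_{j+1}]$ contains no exponent of $x_l$. The second condition removes at most $cm$ indices, and $\rho^{cm}\le e^c$. With $M=\sum_l\Card J_l$, it follows that
\begin{equation}\label{sizes}
\rho^{\Card J_l}\gg m^{1/2}\Pi_l,\qquad m\le M\ll m\log m.
\end{equation}
Moreover, if $j<j'$ runs through the pairs of consecutive elements of $J_l$, then
\begin{equation}\label{bad}
w_{j+1}\le w_{j'},\qquad\prod_{(j,j')}\frac{w_{j+1}}{w_{j'}}\ge e^{-c}.
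\end{equation}

We work in $\C^M$, with coordinates $X_{l,j}$ for $1\le l\le t$ and $j\in J_l$. They serve as both bases of Section 4, with the weights
$$
u_{l,j}=w_j,\qquad v_{l,j}=w_{j+1}.
$$
We identify $\C^t$ with the subspace of $\C^M$ on which $X_{l,j}$ does not depend on $j$. This subspace is the common kernel of the forms $X_{l,j'}-X_{l,j}$ with $j<j'$ consecutive in $J_l$, which we call \emph{differences}. Such a difference has degree $w_{j'}$, and order $w_{j+1}$ at every point of $\C^t$.

Let $r_{l,j}$ be the sum of the terms of $x_l$ with exponent at most $w_j$. The point $r=(r_{l,j})$ satisfies
\begin{equation}\label{approx}
b^{[w_j]}r_{l,j}\in\Z,\qquad|\theta_l-r_{l,j}|\le(cm+1)b^{-w_{j+1}}.
\end{equation}
The least $j\in J_1$ has $w_j\ll m^{11/2}$ and the largest has $w_{j+1}\gg m^6$. As $\theta_1$ is irrational, Liouville's inequality and \eqref{approx} show that the corresponding two numbers $r_{1,j}$ are distinct. So we can fix a difference $\delta$ with
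\begin{equation}\label{delta}
\delta(r)\ne0.
\end{equation}

Let $\Omega_h\subset\C^t$ be the set of the sums of at most $h$ conjugates of $\pm\theta$, with $\Omega_0=\{0\}$. These sets are Galois-stable and increasing, and $\Omega_h\pm\theta\subset\Omega_{h+1}$. We use them for $0\le h\le2S$, where
$$
S=[m^{1+\eps/2}].
$$

\begin{lemma}\label{sesh}
Every closed irreducible curve $C\subset\C^M$ satisfies $e(C)\ge(1+1/M)\,\mu(C,\Omega_{2S})$.
\end{lemma}

\begin{proof}
Write $\mu=\mu(C,\Omega_{2S})$. We may assume that $C$ contains a point $z$ of $\Omega_{2S}$. If it contains no other, compare the zeros and poles of $X_{l,j}-X_{l,j}(z)$ for a coordinate that is not constant on $C$. This gives $e(C)\ge\rho\mu$, which is enough since $M\ge m$.

Otherwise, let $Y$ be the linear span of $C-z$, of dimension $s\le M$. Put $Y_0=Y\cap\C^t$ and $\Omega=(C\cap\Omega_{2S})-z$. Then $\Omega\subset Y_0$ and $Y_0\ne0$. Take $I$ as in (b); it is not empty. Choose a set $\mathcal D$ of differences forming a basis of the dual of $Y/Y_0$. We equip the dual of $Y$ with two weighted bases.
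\begin{itemize}
\item The basis $Z$ consists of $\mathcal D$ and of the $X_{l,\min J_l}$ with $l\in I$. Each form is weighted by its degree on $\C^M$.
\item The basis $Z'$ consists of $\mathcal D$ and of the $X_{l,\max J_l}$ with $l\in I$. Each form is weighted by its order at the origin of $\C^M$.
\end{itemize}
The quantities $e$ and $\mu$ of the curve $C-z$ and the set $\Omega$, computed with these bases, are at most $e(C)$ and at least $\mu$ respectively.

We bound the product of the ratios of the weights from below. Each difference has ratio $w_{j+1}/w_{j'}\le1$, so we may include all the differences. An index $l\notin I$ then contributes at least $e^{-c}$, by \eqref{bad}. The contribution of an index $l\in I$ telescopes to $\rho^{\Card J_l}$. By \eqref{sizes} and (b), the product is
$$
\gg m^{1/2}\,m^{(2+\eps)q},\qquad\text{where }q=\rk(\Lambda\cap Y_0).
$$

Next, $s\Omega\subset\Omega_{4MS}\cap Y_0$. In a fixed basis of $\Lambda$, the points of $\Omega_{4MS}$ have coordinates $\ll MS\ll m^{2+\eps/2}\log m$, and some $q$ of these coordinates determine a point of $\Lambda\cap Y_0$. Hence $\Card(s\Omega)\le m^{(2+\eps)q}$. Lemma \ref{curve} now gives $(\mu/e(C))^s\ll m^{-1/2}$. For large $m$, this implies $e(C)/\mu\ge\exp(1/s)\ge1+1/M$.
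\end{proof}

For a real number $G$, let $F_h^G$ be the span of the polynomials $Q$ on $\C^M$ with
$$
\ord_{\Omega_h}Q-\deg Q\ge G.
$$
By \eqref{adapted}, it is spanned by the elements with $o_i-d_i\ge G$ of any basis adapted to $\Omega_h$. From the definition,
\begin{equation}\label{mult}
F_h^G\cdot F_h^{G'}\subset F_h^{G+G'},\qquad F_{h+1}^G\subset F_h^G.
\end{equation}

We now pass from curves to interpolation. The argument is the usual one for Seshadri constants, see \cite[Section 5.4]{La}. Its weighted form is taken from the work of OpenAI on the irrationality exponent of $\pi$ \cite{OA}.

\begin{lemma}\label{interp}
There is a constant $C_0\ge0$, which may depend on all the preceding data, such that every non-zero polynomial $Q$ satisfies
$$
Q\in F_h^G\quad\text{with}\quad G=\frac{\ord_{\Omega_h}Q}{2M+1}-C_0\qquad(0\le h\le2S).
$$
In particular, every polynomial lies in $F_h^{-C_0}$.
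\end{lemma}

\begin{proof}
Fix $h$. The weights are rational, so there is a positive integer $R$ such that all the $R/u_{l,j}$ and $R/v_{l,j}$ are integers. Embed $\C^M$ in a projective space by the monomials of degree at most $R$, and let $\mathcal X$ be the closure of the image. Let $\mathcal I$ be the ideal sheaf on $\mathcal X$ that is trivial off $\Omega_h$ and is generated at $z\in\Omega_h$ by the $(X_{l,j}-X_{l,j}(z))^{R/v_{l,j}}$. On the blow-up $\mathcal X'$ of $\mathcal I$, let $E$ be the exceptional Cartier divisor and $H$ the pull-back of a hyperplane section.

The strict transform of a curve $C\subset\C^M$ has intersection numbers $Re(C)$ with $H$ and $R\mu(C,\Omega_h)$ with $E$. A curve at infinity does not meet $E$. A contracted curve has intersection number zero with $H$ and negative with $E$. By Lemma \ref{sesh}, the class $H-(1+1/M)E$ is therefore nef. Since $H-\eta E$ is ample for small $\eta>0$, the divisor $2MH-(2M+1)E$ is ample. By Serre's vanishing theorem and \cite[Lemma 5.4.24]{La}, for all large $k$,
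$$
H^1\big(\mathcal X,\mathcal I^{(2M+1)k}(2Mk)\big)=H^1\big(\mathcal X',\mathcal O(2MkH-(2M+1)kE)\big)=0.
$$
For large $k$, the sections of $\mathcal O_{\mathcal X}(2Mk)$ are restrictions of forms on the projective space, so they are polynomials of degree at most $2MkR$ on $\C^M$. Hence every polynomial is the sum of one with $\deg\le2MkR$ and one with $\ord_{\Omega_h}\ge(2M+1)kR$.

Apply this to an element $Q_i$ of a basis adapted to $\Omega_h$. By \eqref{adapted}, if $d_i>2MkR$ and $k$ is large, then $o_i\ge(2M+1)kR$. Only finitely many $d_i$ lie below a given bound. So there is $C_0$ such that $d_i\le\frac{2M}{2M+1}o_i+C_0$, that is, $o_i-d_i\ge o_i/(2M+1)-C_0$, for all $i$. One more application of \eqref{adapted} proves the lemma.
\end{proof}

The proof gives no control on the heights of the polynomials involved, and none will be needed.

\section{Translation by the rational point}

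We use Siegel's Lemma in the form of Bombieri and Vaaler \cite{BV}, combined with Hadamard's inequality. If an integer matrix has rank at most $D$ and rows of Euclidean norm at most $e^B$, with $B\ge0$, then its kernel has a basis of integer vectors whose maximum norms have product at most $e^{BD}$. Each of these norms is at least $1$. Consequently, for any $A>0$,
\begin{equation}\label{siegel}
\text{at most $BD/A$ vectors of this basis have norm greater than $e^A$.}
\end{equation}

Let $L$ be a real number, large in terms of everything introduced so far, including $m$ and $C_0$. Let $V$ be the space of the polynomials of degree at most $L+L/M$, and put
$$
D=\dim V,\qquad\Delta=\frac{e^{-c}L}{33M^2},\qquad B=\frac{L(\log m)^2}{w_0}.
$$
By \eqref{sizes}, we have $B/\Delta\ll m^{-7/2}(\log m)^4$. The elements of $V$ have ordinary total degree at most $2L/w_0$, and $D$ is bounded by a polynomial in $L$. We shall use several times that the product of a quantity $m^{O(L/w_0)}$ by a fixed polynomial in $L$ is at most $e^B$.

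\begin{lemma}\label{arith}
Let $0\le h<2S$, let $G$ be real, and fix a sign. The space $V\cap F_{h+1}^G$ has a subspace $U$ of codimension at most $m^{-4/3}D$ such that
$$
\tau_{\pm r}U\subset F_h^{G-4\Delta}.
$$
\end{lemma}

\begin{proof}
Let $a$ run through the multiples of $\Delta$ with $0\le a<L+L/M+\Delta$. There are $\ll M^2$ of them. Put
$$
T_a=\{Q\in V:\ \deg Q\le a,\ \ord_{\Omega_{h+1}}Q\ge a+G-\Delta\}.
$$
Let $W_a$ be the space of the linear functionals on $V$ that vanish on the polynomials with $\deg<a$ and on those with $\ord_{\Omega_h}>a+G-3\Delta$. Write $T=\sum T_a$ and $W=\sum W_a$.

In a basis adapted to $\Omega_{h+1}$, an element of $V$ with $o_i-d_i\ge G$ lies in $T_a$ for $d_i\le a<d_i+\Delta$. In a basis adapted to $\Omega_h$, if $Q_i\in V$ and $o_i-d_i<G-4\Delta$, then the restriction of $\varphi_i$ to $V$ lies in $W_a$ for $a\le d_i<a+\Delta$. Therefore
\begin{equation}\label{TW}
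V\cap F_{h+1}^G\subset T,\qquad\{Q\in V:\Phi(Q)=0\text{ for all }\Phi\in W\}\subset F_h^{G-4\Delta}.
\end{equation}

We next look for small integer elements of $T_a$ and $W_a$. Let $K'$ be the Galois closure of $K$. For $\omega$ in a fixed integral basis of $K'$, $z\in\Omega_{2S}$ and $u\cdot\alpha\le L+L/M$, consider the functional
$$
\psi_{\omega,z,\alpha}(Q)=\sum_{\sigma\in\mathrm{Gal}(K'/\Q)}\sigma(\omega)\,(\partial_\alpha Q)(\sigma z).
$$
The coordinates of the points of $\Omega_{2S}$ are algebraic integers of modulus $\ll m^2$. So the values of $\psi_{\omega,z,\alpha}$ on the monomials of $V$ are rational integers bounded by $m^{O(L/w_0)}$. The matrix $(\sigma(\omega))$ is invertible. Hence, for fixed $\alpha$ and for $z$ in a Galois-stable set, these functionals have the same span as the functionals $Q\mapsto(\partial_\alpha Q)(z)$.

It follows that $T_a$ is the kernel of an integer matrix of rank at most $D$, with rows of norm at most $e^B$. By \eqref{siegel}, the polynomials of $T_a$ with integer coefficients bounded by $e^{\Delta/2}$ span a subspace $T_a'$ of codimension at most $2BD/\Delta$.

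The space $W_a$ consists of the linear combinations of the $\psi_{\omega,z,\alpha}$, with $z\in\Omega_h$ and $v\cdot\alpha\le a+G-3\Delta$, that vanish on the monomials of $V$ of degree less than $a$. The coefficient vectors of these combinations form the kernel of an integer matrix with at most $D$ rows, of norm at most $e^B$. We apply \eqref{siegel} to this kernel and take images. Thus the elements of $W_a$ whose values on monomials are integers bounded by $e^{\Delta/2+B}$ span a subspace $W_a'$ of codimension at most $2BD/\Delta$.

Let $Q\in T_a$ and $\Phi\in W_{a'}$ be such small integer elements, and put $P(x)=\Phi(\tau_xQ)$. This polynomial has integer coefficients. Since $\Omega_h\pm\theta\subset\Omega_{h+1}$, Lemma \ref{pair} gives
$$
\deg P\le a-a',\qquad\ord_{\pm\theta}P\ge a-a'+2\Delta.
$$
By the first inequality and \eqref{approx}, either $P(\pm r)=0$ or $|P(\pm r)|\ge b^{-(a-a')}$. By the second one and \eqref{approx}, the Taylor expansion at $\pm\theta$ yields
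$$
|P(\pm r)|\le b^{-(a-a')-2\Delta}\sum_\beta|\Phi(\tau_{\pm\theta}\partial_\beta Q)|\,(cm+1)^{|\beta|}.
$$
The last sum is at most
$$
e^{\Delta/2+B}\cdot De^{\Delta/2}\cdot\big(cm+2+\max_l|\theta_l|\big)^{2L/w_0}\le e^{\Delta+2B}<4^\Delta\le b^{2\Delta}.
$$
Hence $P(\pm r)=0$.

We have shown that $W'=\sum W_a'$ vanishes on $\tau_{\pm r}T'$, where $T'=\sum T_a'$. Let $U$ be the space of the $Q\in V\cap F_{h+1}^G\cap T'$ such that all of $W$ vanishes on $\tau_{\pm r}Q$. By \eqref{TW}, it has the required image. Its codimension in $V\cap F_{h+1}^G$ is at most
$$
\dim(T/T')+\dim(W/W')\ll M^2BD/\Delta\ll m^{-3/2}(\log m)^6D,
$$
which is less than $m^{-4/3}D$ for large $m$.
\end{proof}

\section{Completion of the proof of Proposition \ref{P}}

Let $V_0$ be the space of the polynomials of degree at most $L$. As $L\to\infty$, the quotient $D/\dim V_0$ tends to $(1+1/M)^M$. So we may assume that $D\le3\dim V_0$.

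Write the difference in \eqref{delta} as $\delta=X_{l,j'}-X_{l,j}$, and put $k=[L/(Mw_{j'})]$. Then $\delta^kV_0\subset V$. By \eqref{bad}, the order of $\delta^k$ on $\Omega_{2S}$ is $kw_{j+1}\ge e^{-c}L/M-w_{j+1}$. Since $2M+1\le3M$ and $L$ is large, Lemma \ref{interp} gives
\begin{equation}\label{gain}
\delta^k\in F_h^{10\Delta}\qquad(0\le h\le2S).
\end{equation}

We claim that, for $0\le h\le2S-2$ and every real $G$,
\begin{equation}\label{step}
\dim(V_0\cap F_h^{G+\Delta})\ge\dim(V_0\cap F_{h+2}^G)-2m^{-4/3}D.
\end{equation}
Let $Q\in V_0\cap F_{h+2}^G$. By Lemma \ref{arith}, at most $m^{-4/3}D$ linear conditions on $Q$ ensure that $\tau_rQ\in F_{h+1}^{G-4\Delta}$. By \eqref{mult} and \eqref{gain}, we then have
$$
\delta^k\,\tau_rQ\in V\cap F_{h+1}^{G+6\Delta}.
$$
By Lemma \ref{arith} with the other sign, at most $m^{-4/3}D$ further linear conditions on $Q$ ensure that
$$
(\delta-\delta(r))^kQ=\tau_{-r}(\delta^k\,\tau_rQ)\in F_h^{G+2\Delta}.
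$$
Also $\delta^kQ\in F_h^{G+2\Delta}$, directly from \eqref{mult} and \eqref{gain}. Since $\delta(r)\ne0$, there are polynomials $A_1,A_2$ with
$$
A_1\delta^k+A_2(\delta-\delta(r))^k=1.
$$
Both lie in $F_h^{-C_0}$, by Lemma \ref{interp}. Multiplying this identity by $Q$, we obtain $Q\in F_h^{G+2\Delta-C_0}$. As $C_0$ does not depend on $L$, we may assume that $C_0\le\Delta$, and \eqref{step} follows.

We start from $V_0\subset F_{2S}^{-C_0}$ and apply \eqref{step} $S$ times. Since $S\le m^{5/4}$, we find that
$$
\dim(V_0\cap F_0^{S\Delta-C_0})\ge(1-6Sm^{-4/3})\dim V_0>0.
$$
The monomials form a basis adapted to $\Omega_0=\{0\}$, and the order of a monomial at $0$ is $\rho$ times its degree. So $F_0^G$ is spanned by the monomials of degree at least $mG$, and we conclude that $m(S\Delta-C_0)\le L$. On the other hand, \eqref{sizes} gives
$$
m(S\Delta-C_0)\ge m(S-1)\Delta\gg m^{\eps/2}(\log m)^{-2}L.
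$$
For large $m$, this is a contradiction. \qed

\section{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{T3}]
We pass to an extremal subspace, in the manner of Faltings and W\"ustholz \cite{FW}. Suppose that the conclusion fails for infinitely many $m$. Put $\Pi_l=N_l/(2m^6)$ and $\eps'=\min(\frac12,\frac{\eps}{2d})$. After passing to a subsequence, discarding the indices with $\Pi_l<1$ and renumbering, we have $t\ge1$ and
\begin{equation}\label{big}
\Pi_1\ge\cdots\ge\Pi_t\ge1,\qquad\Pi_1\cdots\Pi_t>m^{(2+\eps')d}.
\end{equation}

Let $\Lambda=\Lambda(\theta)$, and let $E_l$ be the span of the first $l$ coordinate forms on $\C^t$. For a complex space $\Psi$ of linear forms on $\C^t$, with common kernel $\Psi^\perp$, put
$$
I(\Psi)=\{l:\Psi\cap E_l\ne\Psi\cap E_{l-1}\},\qquad q(\Psi)=\rk\Lambda-\rk(\Lambda\cap\Psi^\perp),
$$
$$
f(\Psi)=\sum_{l\in I(\Psi)}\log\Pi_l-(2+\eps')\,q(\Psi)\log m.
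$$
With $\Pi_{t+1}=1$, the sum in $f$ equals $\sum_l\log(\Pi_l/\Pi_{l+1})\dim(\Psi\cap E_l)$, and its coefficients are non-negative. The functions $\dim(\Psi\cap E_l)$ and $\rk(\Lambda\cap\Psi^\perp)$ are supermodular. Hence
$$
f(\Psi+\Psi')+f(\Psi\cap\Psi')\ge f(\Psi)+f(\Psi').
$$
The function $f$ takes finitely many values, and the sum of two maximizers is a maximizer. So there is a largest maximizer $\Psi$. It is not zero, since $f(E_t)>0=f(0)$ by \eqref{big}. The automorphisms of $\C$ preserve $\Lambda$ and the $E_l$, hence $f$ and $\Psi$. Thus $\Psi$ is defined over $\Q$.

Pass to a subsequence of $m$ on which $I(\Psi)$ and $q(\Psi)$ are constant. These two data determine $f(\Psi)$ and $\dim\Psi$. So the space $\Psi$ found for one $m$ is the largest maximizer for every other $m$ of the subsequence, and $\Psi$ is now fixed. (The same device appears in \cite{St}.)

Choose a basis $(\psi_l)_{l\in I(\Psi)}$ of $\Psi$ with integer coefficients, such that $\psi_l\in E_l\setminus E_{l-1}$ and $\theta'_l=\psi_l(\theta)$ is an algebraic integer. The $\theta'_l$ are irrational, by the independence hypothesis. For a suitable constant $c$, the number $x'_l=\psi_l(x_1,\dots,x_t)$ is a $cm$-term number and
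$$
|\theta'_l-x'_l|\le c\,b^{-N_l}\le b^{-m^6\Pi_l}.
$$
So (a) of Proposition \ref{P} holds for $\theta'=(\theta'_l)_{l\in I(\Psi)}$.

To check (b), we use the basis $(\psi_l)$ to identify $\Psi$ with the dual of $\C^{I(\Psi)}$. Given a subspace $Y_0$ of $\C^{I(\Psi)}$, let $\Psi'\subset\Psi$ be its annihilator and put $I=I(\Psi)\setminus I(\Psi')$. The $\psi_l$ with $l\in I$ form a basis of $\Psi/\Psi'$, which is the dual of $Y_0$. Since $\Lambda(\theta')$ is the image of $\Lambda$ under $(\psi_l)$, we have $\rk(\Lambda(\theta')\cap Y_0)=q(\Psi)-q(\Psi')$. The inequality $f(\Psi)\ge f(\Psi')$ is therefore exactly (b), with $\eps'$ in place of $\eps$. This contradicts Proposition \ref{P}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
As in \cite{Bu07,BE}, we multiply by $b-1$. The number $\zeta=(b-1)\xi$ has degree $d$, and
$$
\zeta=a_1+\sum_{j\ge1}(a_{n_j+1}-a_{n_j})\,b^{-n_j}.
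$$
Stopping the sum at $j=q$ gives a $2bq$-term number $y_q$ with $|\zeta-y_q|\le b^{-n_q}$. For $1\le i\le t$ and $q=[m^{1/i}]$, the power $y_q^{\,i}$ is a $(2b)^tm$-term number, and $|\zeta^i-y_q^{\,i}|\le b^{-n_q/2}$ when $m$ is large. Apply Theorem \ref{T3} to $\zeta,\zeta^2,\dots,\zeta^t$, with $(2b)^tm$ and $\eps/2$ in place of $m$ and $\eps$. The constant factors are absorbed by $m^{\eps/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
For large $n$, put $m=\nbdc(n,\xi,b)+1$. Theorem \ref{T1} with $t=1$ gives $n<n_m\le m^{2d+13/2}$, and \eqref{alln} follows. Now let $\alpha$ exceed the left-hand side of \eqref{limsup}. Then $q=\nbdc(n_q,\xi,b)\le n_q^\alpha$ for all large $q$. Inserting $n_q\ge q^{1/\alpha}$ in Theorem \ref{T1} and letting $m\to\infty$, we get $1+\frac12+\cdots+\frac1t\le\alpha(2d+6t)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
We may assume that $k\ge6$. The sum is irrational and has $\ll n^{1/k}$ digit changes up to $n$. If it is algebraic of degree $d$, then \eqref{limsup} gives
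$$
k\Big(1+\frac12+\cdots+\frac1t\Big)\le2d+6t\qquad(1\le t\le d-1).
$$
For $t=d-1$, this forces $k<6d$. So we can take $t=[k/6]$, which gives $2d\ge k\log(k/6)-k\ge k(\log k-3)$.
\end{proof}

\section{Final remarks}

The results above remain far from the expected linear growth. The exponent in \eqref{main} still tends to $0$ as $d$ grows, so we do not obtain the transcendence of $\sum b^{-j^k}$ for any $k\ge3$. The factor $\log d$ is gained only for infinitely many $n$, and for small $d$ the bounds of \cite{BBCP,Ka10,Ka12} are stronger where they apply. The method also gives nothing new on the block complexity, the other notion studied in \cite{BE}; see \cite{St} for recent progress on it.

The term $2d$ in Theorem \ref{T3} comes from one place. In Lemma \ref{sesh} we count the points of a box of side about $m^2$ in a lattice of rank up to $d$. Translation by $r$ only calls for the multiples of $\theta$. The other conjugates are present because the spaces $T_a$ and $W_a$ of Section 6 have to be defined over $\Q$. An exponent independent of $d$ would require a way around this.

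Such an exponent should also follow from an $abc$ inequality with a power saving in the error term. An inequality of this kind is claimed in \cite{IUT}, on the basis of inter-universal Teichm\"uller theory. The present paper relies on no form of the $abc$ conjecture or of Vojta's conjecture.

\end{document}
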